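\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{propalph}{Proposition}
\renewcommand{\thepropalph}{\Alph{propalph}}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[lemm]{Remark}
\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\up}{\underline{\varphi}}
\newcommand{\chiinf}{\chi_{\inf}}
\DeclareMathOperator{\dist}{dist}
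\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Typical low-temperature phase transitions in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that low-temperature phase transitions can occur with probability close to~$1$.
There is an open set of one-parameter families of smooth maps of the two-torus with the following property: For a generic family in this set and most parameters, the geometric pressure of an isolated, topologically exact set freezes at a positive temperature, although all Lyapunov exponents are bounded away from zero.
The earlier examples were obtained by prescribing a critical orbit.
Here the critical orbits form a tree, and the transition is caused by the extremal behavior of an associated branching random walk.
\end{abstract}

\maketitle

\section{Introduction}
For a uniformly hyperbolic system, the pressure of a H\"older continuous potential is a real analytic function of the temperature~\cite{Bow75}.
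For the geometric potential of a one-dimensional map with critical points analyticity can fail, but in a restricted way~\cite{MS00,PRL11,PRL19}.
At positive temperatures the only possible singularity of a transitive map in the classes studied there is a \emph{freezing}, after which the pressure is linear.
The usual cause is lack of expansion: If there are invariant measures with arbitrarily small Lyapunov exponent, then the pressure freezes at its first zero.

A second cause was found by Makarov and Smirnov for conformal Cantor sets~\cite{MS03}, and by Coronel and Rivera-Letelier in the quadratic family~\cite{CRL13}, see also~\cite{CRL15,CRL19}.
Their maps freeze even though the Lyapunov exponents are bounded away from zero.
These are the \emph{low-temperature phase transitions}.
They are constructed by prescribing the whole itinerary of a non-recurrent critical point, and non-recurrent quadratic maps occupy a set of parameters of zero Lebesgue measure~\cite{San98}.
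This raises the question of whether such a transition is always exceptional, or whether it can be met by choosing a parameter at random in a typical family.
We show that in dimension two it can.

We describe the mechanism informally.
In~\cite{CRL13} the transition is governed by a postcritical series $\sum_n \exp(-tW_n/2)$, where~$W_n$ is the logarithm of the derivative along the critical orbit minus its linear part.
The series has to converge, so~$W_n$ has to tend to~$+\infty$.
For a random parameter one expects~$W_n$ to behave as a centered random walk, which does not.
For our maps the critical points in the invariant set form a Cantor set, and their orbits separate from each other like the branches of a tree.
The numbers~$W_n$ then behave as a \emph{branching} random walk, and the linear part to be subtracted is the one given by its lowest particle.
With this centering the lowest particle does tend to~$+\infty$, at a logarithmic rate~\cite{Bra78,HS09}.
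So the postcritical series converges at low temperatures with no tuning of the parameter.
The transition is in this sense a counterpart of the frozen phase of the polymer on a tree of Derrida and Spohn~\cite{DS88}.

Phase transitions in higher dimensions are known for other reasons.
D\'iaz, Gelfert and Rams obtain several of them from non-generic cycles between saddles of different indices~\cite{DGR14}.
Bomfim and Varandas show that $C^1$ generic non-Anosov surface diffeomorphisms have phase transitions~\cite{BV23}.
Both results exploit a loss of hyperbolicity.
In the opposite direction, see~\cite{Tak16} for the removal of a transition in H\'enon-like maps and~\cite{LY26} for strong positive recurrence on surfaces.
To our knowledge, no low-temperature phase transition was known to persist for a set of parameters of positive measure in a typical family.

\subsection{Statements of results}
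Put $\T:=\mathbb{R}/\mathbb{Z}$ and $\psi(x):=\frac18\sin(2\pi x)$.
Given large integers~$m$ and~$L$, put $\Lambda:=L^4$ and consider the family of maps of~$\T^2$
$$ F^0_a(\xi,x):=(\Lambda\xi,\ a+L\psi(x)),\qquad a\in\T. $$
A \emph{$C^r$ family} is a~$C^r$ map $\T\times\T^2\to\T^2$.
The families we consider are arbitrary perturbations of~$(F_a^0)$, not necessarily skew products.
For a map~$F$ close to some~$F^0_a$, let~$K(F)$ be the set of points whose forward orbit stays in the union of the~$m$ annuli
$$ [i/\Lambda,(i+\tfrac12)/\Lambda]\times\T,\qquad 1\le i\le m. $$
It is an isolated invariant set, homeomorphic to the product of a Cantor set and a circle.
For an invariant probability measure~$\mu$ on~$K(F)$ put $\chi(\mu):=\int\log|\det DF|\,d\mu$, and put
$$ P_F(t):=\sup_\mu\{h_\mu(F)-t\chi(\mu)\},\qquad \chiinf(F):=\inf_\mu\chi(\mu). $$
The function~$P_F$ is the \emph{geometric pressure function}.
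As in~\cite{CRL13}, a \emph{low-temperature phase transition} is a number~$t_*>0$ at which~$P_F$ is not real analytic and $P_F(t_*)<0$.

\begin{main}
Let~$\varepsilon>0$.
If~$m$ is large, and~$L$ is large in terms of~$m$, then there is a~$C^2$ neighborhood~$\cU$ of~$(F^0_a)$ with the following property.
For each~$r$ in $\{2,3,\ldots,\infty\}$, each family~$(F_a)$ in a residual subset of the~$C^r$ families in~$\cU$, and each~$a$ outside a set of Lebesgue measure at most~$\varepsilon$, the map~$F=F_a$ satisfies:
\begin{enumerate}
\item[1.]
$F$ is topologically exact on~$K(F)$, and both Lyapunov exponents of each ergodic measure on~$K(F)$ are at least~$\frac13\log L$.
\item[2.]
There is~$t_*$ in~$(0,+\infty)$ such that $P_F(t)>-t\chiinf(F)$ for $0\le t<t_*$ and $P_F(t)=-t\chiinf(F)$ for~$t\ge t_*$.
In particular, $F$ has a low-temperature phase transition at~$t_*$.
\item[3.]
No invariant measure attains~$\chiinf(F)$, and for~$t>t_*$ there is no equilibrium state for the potential $-t\log|\det DF|$.
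\end{enumerate}
\end{main}

The proof also identifies~$\chiinf(F)$ in terms of the speed of the branching random walk, see~\eqref{e:chistar}.
We do not determine the order of the transition.

\begin{rema}
The restriction to a residual set cannot be dropped.
For the product~$F_a^0$ the first factor adds entropy~$\log m$ at no cost, so $P_{F_a^0}(t)\ge\log m-t\chiinf(F_a^0)$ for all~$t \ge 0$, and part~2 fails.
\end{rema}

\subsection{Organization}
In~\S\ref{s:prelim} we reduce to a skew product and prove the distortion estimates.
In~\S\ref{s:reduced} we state Propositions~\ref{p:annealed}--\ref{p:line} and deduce the Main Theorem.
They are proved in~\S\S\ref{s:annealed}--\ref{s:line}, in this order.

The comparison of the pressure with a postcritical series and a critical line follows the plan of~\cite{MS03,CRL13}.
The binding argument and the exclusion of parameters go back to~\cite{Jak81,BC85}; we use the distortion scale of Tsujii~\cite{Tsu93} and a large multiplier as in~\cite{WY06}.
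The model is related to that of Viana~\cite{Via97}.
In~\S\ref{s:annealed} we use operator renewal theory~\cite{Sar02}, and in~\S\ref{s:line} the transversality method~\cite{PoS95,PeS96}.

The main difficulty is that the parameters must be excluded at \emph{exactly} the critical speed, which itself depends on the parameter.
A loss of a constant factor at each scale, harmless in the usual arguments, would destroy the logarithmic effect.
In~\S\ref{s:parameters} we avoid it by constructing in parameter space a version of the additive martingale of~\cite{Big77}, with summable errors.

\section{Preliminaries}\label{s:prelim}
Constants are chosen in the following order: $\varepsilon$, then~$m\ge25$, then an integer~$n_0$ (in~\S\ref{s:parameters}), then~$L$, and last a number~$\tau>0$ that measures the size of~$\cU$.
Each of~$L$ and~$1/\tau$ is taken large in terms of the preceding constants without further mention.
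The letters~$C$ and~$c$ denote positive constants that depend only on~$m$.
The symbol~$o(1)$ denotes a quantity that tends to~$0$ as~$L\to+\infty$, uniformly in the map and in the number of iterates.
We write~$S_n$ for Birkhoff sums.

\subsection{Reduction to a skew product}
Identify $\Sigma:=\{1,\ldots,m\}^{\mathbb{N}_0}$ with the Cantor set in~$[0,1]$ generated by the maps $\theta\mapsto i\theta:=(\theta+2i)/L^2$.
For a word~$w$, denote by~$w\theta$ the concatenation and by~$[w]$ the cylinder.
Put $\Omega:=\Sigma\times\T$, and let~$\lambda$ be the product of the uniform Bernoulli measure and the Lebesgue measure.

\begin{lemm}\label{l:reduction}
If~$\cU$ is small enough, then for each family in~$\cU$ the map~$F_a|_{K(F_a)}$ is conjugate to a skew product $(i\theta,x)\mapsto(\theta,f_{a,i\theta}(x))$ on~$\Omega$, and
$$ |\det DF_a|=\Lambda e^{u}|f'| $$
for a function~$u$ of~$(a,\theta,x)$.
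The Lyapunov exponents of an ergodic measure are the averages of~$\log\Lambda+u$ and of~$\log|f'|$.
The function $f-a-L\psi$, its derivatives in~$a$ and~$x$, and the function~$u$ are bounded by~$\tau$ and are $\tau$-Lipschitz in~$(a,\theta,x)$.

More generally, let~$b$ be a small vector parameter, and consider sequences of restrictions of~$F_a$ to the annuli, each followed by a vertical translation by~$0$ or by a coordinate of~$b$.
Each sequence determines~$f$ and~$u$.
After subtracting the first translation from~$f$, the bounds above hold with any coordinate of~$b$ as an additional variable.
If two sequences share their first~$k\ge1$ terms, then their maps~$f$ are $\tau L^{-2k}$-close in~$C^1$ with respect to these variables, and their functions~$u$ are $\tau L^{-2k}$-close.
\end{lemm}
\begin{proof}
This is the graph transform~\cite{HPS77}.
Let $G=(G^1,G^2)$ be a term of the sequence.
The preimage by~$G$ of an almost vertical circle $\xi=g(x)$, with values in $[\frac1{2\Lambda},\frac14]$, is the graph of the solution~$\tilde g$ of
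$$ G^1(\tilde g(x),x)=g(G^2(\tilde g(x),x)). $$
We treat the parameters as further variables of~$g$.
The derivative $\partial_\xi G^1$ is close to~$L^4$, the first two derivatives of~$G^2$ are~$O(L)$, and the model has constant graphs.
Differentiating the equation twice shows that $g\mapsto\tilde g$ preserves the graphs whose first derivatives are small and have small Lipschitz constant, and that it contracts the~$C^1$ distance by a factor $O(L/\Lambda)\le L^{-2}$.
So a sequence~$(G_j)$ has a unique sequence of such graphs~$(g_j)$ with~$G_j$ mapping the $j$-th into the next, and the dependence of~$g_0$ on the terms from the $k$-th on is~$O(L^{-2k})$ in~$C^1$.
The horizontal distance to the graphs is expanded, so they contain every point with the given itinerary.
Put $f(x):=G_0^2(g_0(x),x)$.
In the bases $\{(1,0),(g_j',1)\}$ the derivative of~$G_0$ is triangular, with diagonal entries~$f'$ and $\Lambda e^u:=\partial_\xi G_0^1-(g_1'\circ f)\,\partial_\xi G_0^2$.
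For the model, $f$ and~$u$ do not depend on the graphs.
So all of the estimates carry a factor that tends to~$0$ with the size of~$\cU$.
\end{proof}

From now on~$F=F_a$ denotes the skew product, and we call such maps \emph{admissible}.
We measure the distance between two of them by the uniform distance between their triples~$(f,f',u)$.
In order to differentiate in~$\theta$, we extend~$f$ and~$u$ to~$\theta$ in~$[0,1]$ by affine interpolation on the gaps of~$\Sigma$.
For a function~$\rho$ on~$[0,1]\times\T$ put $\|\rho\|:=\sup|\rho|+\Lip(\rho)$.

\subsection{Large times}
Put $d:=|f'|/L\le1$ and $\phi:=\log d+2u$.
Each fiber contains two critical points, and~$d$ is comparable to the distance to the nearest one, with absolute constants.
A \emph{root} is a choice of a symbol~$i$ and of one of the two critical points.
A root and a sequence~$\theta$ determine a \emph{critical value}~$v=v(a,\theta)$, the image of the chosen critical point in the fiber of~$i\theta$.
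We write $v_j:=F^j(v)$.

For a point~$z$ write $z_j=(\theta_j,x_j):=F^j(z)$ and $d_j:=d(z_j)$, and put
$$ \Pi_n:=\prod_{j<n}d_j,\qquad D_n:=L^n\Pi_n=|Df^n(z)|,\qquad \frac1{\ell_n}:=\sum_{j<n}\frac{2^{n-j}D_j}{d_jD_n}, $$
with $\ell_n:=0$ if~$\Pi_n=0$.
Then $\ell_n\ge\Pi_n^2$ and $\ell_{n+1}^{-1}=\frac2{Ld_n}(\ell_n^{-1}+d_n^{-1})$.
Put $R:=L^{1/2}$, and say that~$n$ is a \emph{large time} of~$z$ if~$\ell_n\ge R$.
Time~$0$ is large.
The recursion gives $\ell_{j+1}\ge\frac L{4R}d_j^2\min\{\ell_j,R\}$.
Therefore
\begin{equation}\label{e:gap}
\text{if $n$ is large and none of $n+1,\ldots,n+k$ is, then }\Pi_k(z_n)\le L^{-k/5}.
\end{equation}
Since~$d\le1$ is Lipschitz and~$|f'|\le L$, for two points that share their first~$k$ symbols and two parameters we have
\begin{equation}\label{e:lip}
|\Pi_k-\widetilde\Pi_k|\le CL^{k-1}(|x_0-\tilde x_0|+|a-\tilde a|)+C|\theta_k-\tilde\theta_k|.
\end{equation}

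We consider two kinds of orbits depending on a pair~$(t,\theta)$.
In the \emph{phase case} the map is fixed and $z_0=(\theta,t)$.
In the \emph{parameter case} a root is fixed, $t=a$, and $z_0=v(a,\theta)$.
In the parameter case we assume that the reference orbit satisfies
\begin{equation}\label{e:trans}
\textstyle\sum_{j=1}^nD_j^{-1}\le1/10.
\end{equation}

\begin{lemm}\label{l:distortion}
Let~$(t,\theta)$ and~$(\tilde t,\tilde\theta)$ share their first~$n$ symbols, and suppose that $\Delta:=D_n|t-\tilde t|+|\theta_n-\tilde\theta_n|$ is at most~$c\ell_n$.
Then for~$j\le n$ we have $\frac12\le|\partial_tx_j|/D_j\le2$ and
$$ |x_j-\tilde x_j|\le4D_j|t-\tilde t|+\tau L^{-2(n-j)}|\theta_n-\tilde\theta_n|. $$
Moreover $\sum_{j\le n}|S_j\phi-S_j\tilde\phi|\le C\Delta/\ell_n$, and each of $\log D_j$, $\log\ell_n$ and $\log|\partial_tx_n|$ changes by at most~$C\Delta/\ell_n$.
The same holds, with~$|\theta_n-\tilde\theta_n|$ replaced by~$1$, for two sequences as in Lemma~\ref{l:reduction} that agree before time~$n$.
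\end{lemm}
\begin{proof}
Interpolate linearly between the two sets of data, and denote by a dot the derivative along the path.
Consider the initial part of the path on which all~$d_j$, $D_j$ and~$\ell_n$ stay within a factor~$2$ of their initial values.
We have $\partial_tx_j=Df^j(z_0)T_j$, where~$T_j=1$ in the phase case and $T_j=\sum_{i\le j}\partial_af(z_{i-1})/Df^i(z_0)$ in the parameter case.
Here~$z_{-1}$ is the critical point.
By~\eqref{e:trans}, $T_j$ is in~$[\frac12,2]$.
The change of~$\theta$ modifies the $i$-th map by at most $\tau L^{-2(n-i)}|\theta_n-\tilde\theta_n|$, and this error is multiplied by at most~$L$ at each later step.
This gives the bound on~$|x_j-\tilde x_j|$.
As $L^{-2(n-j)}\le D_j/D_n$, and~$D_j\ge1$ in the parameter case, we get $|\dot d_j|+|\dot u(z_j)|\le C\Delta D_j/D_n$.
Hence
$$ \textstyle\sum_{j<n}2^{n-j}(|\dot d_j|/d_j+|\dot u(z_j)|)\le C\Delta/\ell_n. $$
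This bounds the derivatives of the~$S_j\phi$, of~$\log D_j$ and of~$\log\ell_n$ as required and, by~\eqref{e:trans}, also that of~$T_n$.
If~$c$ is small, the initial part is therefore the whole path.
\end{proof}

Let~$n\ge1$ be a large time at~$(t,\theta)$.
Let~$w$ consist of the first~$n$ symbols of~$\theta$, and let~$I$ be the dyadic interval containing~$t$ with $R^{1/2}\le|I|D_n<2R^{1/2}$.
We call $S=I\times[w]$ the \emph{cell of time~$n$} around~$(t,\theta)$.
Two cells of time~$n$ are nested or disjoint.
When we sum over a collection of cells, we keep only the maximal ones.

\begin{lemm}\label{l:cell}
On a cell of time~$n$ we have $\ell_n\ge R/2$, and the quantities in Lemma~\ref{l:distortion} vary by~$o(1)$.
The image by~$z_n$ of the normalized measure of the cell has density~$1+o(1)$ with respect to~$\lambda$.
\end{lemm}
\begin{proof}
On the cell $\Delta/\ell_n\le3R^{-1/2}$.
For each continuation of~$w$, the map $t\mapsto x_n$ wraps~$I$ at least~$R^{1/2}/3$ times around the circle, with derivative constant up to a factor~$1+o(1)$.
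\end{proof}

\subsection{The limit walk}\label{ss:walk}
Put $\Gamma_\infty(\sigma):=m\int_\T|\psi'|^{-\sigma}dx$.
The function $G(\sigma):=\sigma^{-1}\log\Gamma_\infty(\sigma)$ tends to~$+\infty$ at both ends of~$(0,1)$, and $(\sigma^2G')'=\sigma(\log\Gamma_\infty)''>0$.
So it has a unique critical point~$s_\infty$, which is a non-degenerate minimum.
Put $\kappa_\infty:=G(s_\infty)\ge\log m$, and fix $s_\infty<s_1<s_2<1$.
Since $G(s_1)>\kappa_\infty$, there are~$\delta>0$ and~$\Theta>1$ such that
\begin{equation}\label{e:strict}
m\int_{\{|\psi'|\ge2\delta\}}\exp\bigl(-s_1(\log|\psi'|+\kappa_\infty)\bigr)\,dx>\Theta.
\end{equation}
Finally, fix~$\eta>0$ with $(1-\eta)(s_2-2\eta)\ge s_1$.
All of these constants depend only on~$m$.

\section{Reduced statement}\label{s:reduced}
The first proposition defines the critical speed~$\kappa$ of an admissible map.
Given~$\gamma>0$, say that~$F$ is \emph{$n$-tame} if $\Pi_j(v)\ge L^{-\gamma j}$ for every critical value~$v$ and every~$j\le n$.
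Say it is \emph{tame} if this holds for every~$n$.

\begin{propalph}\label{p:annealed}
There is~$\gamma$ in~$(0,1)$, depending only on~$m$, such that to each admissible map~$F$ one can associate numbers $s=s_\infty+o(1)$ and $\kappa=\kappa_\infty+o(1)$, and a measure~$\nu$ on~$\Omega$ of mass~$1+o(1)$, with the following properties.
Put
$$ X:=\phi+\kappa\quad\text{and}\quad Z_k(\sigma,\rho):=m^k\int\rho\,e^{-\sigma S_kX}d\lambda. $$
\begin{enumerate}
\item[1.]
If~$k\ge1$ and $\dist(F,\widetilde F)\le L^{-k/\gamma}$, then $|s-\tilde s|$, $|\kappa-\tilde\kappa|$ and $|\nu(\rho)-\tilde\nu(\rho)|/\|\rho\|$ are at most~$L^{-\gamma k}$.
\item[2.]
If~$F$ is $n$-tame, then there is $c_F=1+o(1)$ such that for $1\le k\le n$,
$$ |Z_k(s,\rho)-c_F\nu(\rho)|\le L^{-\gamma k}\|\rho\|\quad\text{and}\quad\int\Pi_k^{-s_2}d\lambda\le C^k. $$
\item[3.]
If~$F$ is tame, then $Z_k(\sigma,1)\le C\exp(Ck(\sigma-s)^2)$ for~$|\sigma-s|\le c$ and all~$k$.
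\end{enumerate}
\end{propalph}

Let~$B>0$ be the absolute constant given by Proposition~\ref{p:pressure} below.
For a critical value~$v$ put $W_n:=S_nX(v)-B$.
Note that if~$W_j\ge0$ for $1 \le j\le n$ and all~$v$, then $\Pi_j(v)\ge C^{-j}$, so~$F$ is $n$-tame.
Put
\begin{equation}\label{e:chistar}
\chi_*:=\log\Lambda+\tfrac12(\log L-\kappa).
\end{equation}

\begin{defi}
An admissible map satisfies the \emph{barrier condition} if the following hold, the first two for every critical value.
\begin{enumerate}
\item[(B1)]
$W_n\ge0$ for all~$n\ge1$, and the times $1,\ldots,n_0$ are large.
\item[(B2)]
If~$n\ge n_0$ is the last large time smaller than~$p$, then $W_p\ge\eta W_n+2(p-n)$.
\item[(B3)]
The sum over all roots, all~$n\ge n_0$ and all words~$w$ of length~$n$ of
$$ \sup\{e^{-s_1W_n}\mid\theta\in[w],\ n\text{ is a large time of }v\} $$
is finite, where the supremum of the empty set is~$0$.
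\end{enumerate}
\end{defi}

\begin{propalph}\label{p:pressure}
There is an absolute constant~$B$ such that every map~$F$ satisfying the barrier condition satisfies part~1 of the Main Theorem, has $\chi(\mu)>\chi_*$ for each invariant measure~$\mu$, and has $P_F(t)\le-t\chi_*$ for large~$t$.
If in addition
\begin{equation}\label{e:attained}
\liminf_{n\to+\infty}\tfrac1n\inf_vW_n=0,
\end{equation}
then $\chiinf(F)=\chi_*$.
\end{propalph}

\begin{propalph}\label{p:parameters}
If~$m$ is large in terms of~$\varepsilon$, then there is~$n_0$ such that for every family in~$\cU$ the barrier condition holds outside a set of parameters of measure at most~$\varepsilon$.
\end{propalph}

\begin{propalph}\label{p:line}
For a residual set of~$C^r$ families in~$\cU$, almost every parameter satisfying~\emph{(B1)} satisfies~\eqref{e:attained}.
\end{propalph}

\begin{proof}[Proof of the Main Theorem]
By Propositions~\ref{p:parameters} and~\ref{p:line}, for a generic family all of the hypotheses of Proposition~\ref{p:pressure} hold outside a set of parameters of measure at most~$\varepsilon$.
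This gives part~1 and the first assertion of part~3.
The function $t\mapsto P_F(t)+t\chi_*$ is finite, convex, non-increasing and non-negative on~$[0,+\infty)$.
It is at least~$\log m$ at~$t=0$ and it vanishes for large~$t$.
Its first zero~$t_*$ satisfies part~2.
An equilibrium state~$\mu$ for~$t>t_*$ would satisfy $t(\chi(\mu)-\chi_*)=h_\mu\le t_*(\chi(\mu)-\chi_*)$, which contradicts $\chi(\mu)>\chi_*$.
\end{proof}

\section{The annealed pressure}\label{s:annealed}
This section is devoted to the proof of Proposition~\ref{p:annealed}.
We cut orbits into blocks, whose length depends only on the distance from their first point to the critical set.
Blocks that do not expand enough are discarded, so that the construction makes sense for every admissible map.

Put $\epsilon_1:=(1-s_2)/100$ and $L_1:=L^{1+4\epsilon_1}$.
Let~$\zeta$ be the function equal to~$1$ on~$[0,1]$, to~$0$ on~$[2,+\infty)$, and affine in between.
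Put $\alpha_{>0}:=1$ and~$\beta_1:=1$, and
$$ \alpha_{>p}:=\zeta(L_1^{p/2}d),\qquad\alpha_p:=\alpha_{>p-1}-\alpha_{>p},\qquad\beta_{p+1}:=1-\zeta(L^{\epsilon_1p}\,\Pi_p\circ F)\qquad(p\ge1). $$
On the support of~$\alpha_p$ we have $L_1^{-p/2}\le d\le2L_1^{-(p-1)/2}$.
If $d(z)\le CL_1^{-p/2}$ and~$v$ is the image of the nearest critical point in the fiber of~$z$, then~$F(z)$ is within~$CLd(z)^2$ of~$v$.
So by~\eqref{e:lip},
\begin{equation}\label{e:bind}
|\Pi_p(F(z))-\Pi_p(v)|\le CL^{-4\epsilon_1p}.
\end{equation}
For a complex number~$\sigma$ with $0\le\Re\sigma\le s_2$ put
$$ \cR_p\rho(y):=\sum_{z\in F^{-p}(y)}\frac{\alpha_p\beta_p\,e^{-\sigma S_p\phi}\rho}{|Df^p|}(z),\qquad l(\rho):=\lambda(\cR_1\rho). $$
Note that $\int\cR_p\rho\cdot\varphi\,d\lambda=m^p\int\alpha_p\beta_pe^{-\sigma S_p\phi}\rho\cdot\varphi\circ F^p\,d\lambda$.

\begin{lemm}\label{l:blocks}
With $\gamma_1:=(1-s_2)/10$, we have $\|\cR_1\rho-l(\rho)\|\le L^{-\gamma_1}\|\rho\|$ and, for~$p\ge2$, $\|\cR_p\rho\|\le L^{-\gamma_1p}\|\rho\|$.
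\end{lemm}
\begin{proof}
Suppose~$\|\rho\|=1$, and group the non-zero terms according to the dyadic number~$\varrho$ with $\varrho\le d(z)<2\varrho$.
Each term is at most $C^p\varrho^{-1-s_2}L^{-p+2\epsilon_1p}$.
If~$p\ge2$ and~$\beta_p$ is not zero at a point of the group, then by~\eqref{e:bind} the function $\Pi_{p-1}\circ F$ does not vanish between the corresponding critical point and any point of the group near it.
So, for every~$p$ and each of the~$m^p$ base preimages, the group lies in four arcs on which~$f^p$ is monotone and has an image of length at most~$C\varrho^2L^p$.
As $\varrho^2\ge L_1^{-p}/4$, the group has at most $C^p\varrho^2L^{p+4\epsilon_1p}$ terms.
Summing over~$\varrho$,
$$ \sup|\cR_p\rho|\le C^pL^{6\epsilon_1p}L^{-(1-s_2)(p-1)/2}. $$

Now move~$y$ at unit speed.
The point~$z_j$ moves at speed at most $C/|Df^{p-j}(z_j)|$.
This is at most $CL^{\epsilon_1p}/(\varrho L^p)$ for~$j=0$, and at most $CL^{\epsilon_1p-(p-j)}$ for $1\le j<p$, in which case $d_j\ge L^{-\epsilon_1p}$.
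Since $\varrho^2L^p\le4L$, we obtain $\sum_{j<p}|\dot z_j|/d_j\le CL^{2\epsilon_1p}/(\varrho^2L^p)$.
The derivative of a term, including that of the cut-off functions, is at most a constant times this sum times the bound on the term.
Hence
$$ \Lip(\cR_p\rho)\le C^pL^{8\epsilon_1p-p}\sum_\varrho\varrho^{-1-s_2}\le C^pL^{12\epsilon_1p-(1-s_2)p/2}. $$
The lemma follows from these two estimates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:annealed}]
Put $\cG_0:=\operatorname{Id}$ and $\cG_k:=\sum_{p_1+\cdots+p_i=k}\cR_{p_i}\cdots\cR_{p_1}$.
Let~$\sigma$ vary in a small disk around~$s_\infty$ on which~$\Gamma_\infty$ does not vanish, so that $l(1)=\Gamma_\infty(\sigma)+o(1)$.
For a complex number~$\omega$ with $|\omega|\le L^{\gamma_1/4}$, write $\sum_p\omega^p\cR_p\rho=\omega\,l(\rho)+\cQ(\omega)\rho$.
By Lemma~\ref{l:blocks} we have $\|\cQ(\omega)\|\le2L^{-3\gamma_1/4}$.
With $\cQ':=(\operatorname{Id}-\cQ(\omega))^{-1}$,
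$$ \sum_{k\ge0}\omega^k\cG_k\rho=\cQ'\rho+\frac{\omega\,l(\cQ'\rho)}{1-\omega\,l(\cQ'1)}\,\cQ'1. $$
The denominator is $1-\omega\,l(1)+O(L^{-\gamma_1/2})$.
By Rouch\'e's theorem it has a single zero~$1/\Gamma(\sigma)$.
The function~$\Gamma$ is holomorphic and equal to~$\Gamma_\infty+o(1)$.
The right-hand side is~$O(\|\rho\|)$ on the circle $|\omega|=L^{\gamma_1/4}$, so the residue theorem gives
\begin{equation}\label{e:renewal}
\|\cG_k\rho-\Gamma(\sigma)^k\nu^\sigma(\rho)h^\sigma\|\le CL^{-\gamma_1k/4}\|\rho\|.
\end{equation}
Here the function $h^\sigma=1+o(1)$ is normalized by $\lambda(h^\sigma)=1$, and~$\nu^\sigma$ is a bounded functional, holomorphic in~$\sigma$, with $\nu^\sigma(1)=1+o(1)$.
For real~$\sigma$ the functional $\nu^\sigma(\rho)=\lim_k\Gamma^{-k}\lambda(\cG_k\rho)$ is positive, so it is a measure on~$\Omega$.
Let~$s$ be the critical point of $\sigma^{-1}\log\Gamma(\sigma)$ near~$s_\infty$, which is real and uniformly non-degenerate.
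Let~$\kappa$ be the critical value and put $\nu:=\nu^s$.
Thus $\Gamma(s)e^{-s\kappa}=1$ and $\log\Gamma(\sigma)-\sigma\kappa=O((\sigma-s)^2)$.

\partn{1}
The number~$\lambda(\cG_k\rho)$ is the integral of~$m^k\rho$ against a sum of at most~$2^k$ products of functions $\alpha_p\beta_pe^{-\sigma S_p\phi}$, evaluated along the orbit.
Because of the cut-offs, it is a Lipschitz function of~$F$ with constant~$L^{Ck}\|\rho\|$.
By~\eqref{e:renewal}, $\Gamma$ equals $\lambda(\cG_{k+1}1)/\lambda(\cG_k1)$ up to an error $C^kL^{-\gamma_1k/4}$, and $\nu^\sigma(\rho)$ equals $\Gamma^{-k}\lambda(\cG_k\rho)$ up to that error times~$\|\rho\|$.
So if~$\gamma$ is small and $\dist(F,\widetilde F)\le L^{-k/\gamma}$, then~$\Gamma$ and~$\nu^\sigma$ change by at most $C^kL^{-\gamma_1k/4}$, uniformly in~$\sigma$.
Part~1 follows from Cauchy's estimates and the non-degeneracy of~$s$.

\partn{2}
Take $\gamma\le\epsilon_1/2$.
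If~$F$ is $n$-tame and~$1 \le p\le n$, then~\eqref{e:bind} shows that $\Pi_p\circ F\ge2L^{-\epsilon_1p}$, and hence~$\beta_{p+1}=1$, on the support of~$\alpha_{>p}$.
So no block of length at most~$n$ is discarded.
Iterating the identity $1=\alpha_1+\cdots+\alpha_j+\alpha_{>j}$, we obtain for~$k\le n$
$$ m^k\int\rho\,e^{-\sigma S_k\phi}d\lambda=\sum_{j=0}^k\cE_j(\cG_{k-j}\rho),\quad\text{where }\cE_j(\rho):=m^j\int\alpha_{>j}\,\rho\,e^{-\sigma S_j\phi}d\lambda. $$
For~$j\ge1$ we have $|\cE_j(\rho)|\le C^jL^{\epsilon_1j-(1-s_2)j/2}\sup|\rho|\le L^{-\gamma_1j}\sup|\rho|$.
Together with~\eqref{e:renewal}, this gives the first estimate of part~2, with $c_F=\sum_{j\le n}\Gamma(s)^{-j}\cE_j(h^s)$.
It also gives part~3.
For~$\sigma=s_2$, Lemma~\ref{l:blocks} gives $\|\cG_k\|\le C^k$, and the second estimate of part~2 follows.
\end{proof}

\section{Estimating the geometric pressure function}\label{s:pressure}
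In this section we prove Proposition~\ref{p:pressure}.
We use the following result of Liao and Wang~\cite{LW18}: For a~$C^{1+\alpha}$ map~$F$ of a compact manifold, critical points allowed, the entropy of an invariant measure is at most its folding entropy minus the integral of the sum of its negative Lyapunov exponents.
The folding entropy is the conditional entropy of the partition into points given the partition into fibers of~$F$.

Fix a map~$F$ satisfying the barrier condition, and put
$$ Y:=\log|\det DF|-\chi_*=\log|f'|+u-\tfrac12(\log L-\kappa). $$
Let~$z$ be a non-critical point, let~$v$ be the image of the nearest critical point in its fiber, and let~$\Delta$ be the length of the image of the arc between them.
Then~$|f'(z)|^2$ is comparable to~$L\Delta$.
In the rest of this section $d_j$, $D_j$, $\ell_j$ and~$W_j$ refer to the orbit of~$v$.
Put $k_j:=j+1-n_j$, where~$n_j\le j$ is the last large time.
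Given a small absolute constant~$c_0$, let~$p=p(z)\ge1$ be the least integer such that
$$ \Delta\,k_{p-1}^2D_{p-1}/d_{p-1}\ge c_0. $$
It exists because~$D_j\ge2^j$.

\begin{lemm}\label{l:excess}
There is an absolute constant~$B$ such that $S_{p(z)}Y(z)\ge1$ for all non-critical~$z$, and such that for large~$t$ and all~$y$ in~$\Omega$,
\begin{equation}\label{e:sum}
\sum_{z\,:\,F^{p(z)}(z)=y}\exp(-tS_{p(z)}Y(z))\le1.
\end{equation}
\end{lemm}
\begin{proof}
If~$p\ge2$ and $n'=n_{p-2}$, then $\sum_{j<n'}D_j/d_j\le D_{n'}/\ell_{n'}\le D_{n'}/d_{n'}$.
The minimality of~$p$ and $\sum k^{-2}<2$ then give $\Delta\sum_{j<p-1}D_j/d_j\le3c_0$.
By the usual induction, $f^{p-1}$ has distortion at most~$2$ on the arc from~$v$ to~$F(z)$, and the lengths of its first~$p-1$ iterates add up to at most~$6c_0$.
Put $n:=n_{p-1}$ and $k:=k_{p-1}=p-n$.
With absolute constants,
$$ |Df^p(z)|^2\gtrsim L\Delta D_{p-1}^2\gtrsim Ld_{p-1}D_{p-1}/k^2=D_p/k^2, $$
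and $|S_pu(z)-S_pu(v)|\le1$.
So $S_pY(z)\ge\frac12S_pX(v)-\log k-C_0$ for an absolute constant~$C_0$.
Put $B:=2C_0+2$.
If~$n<n_0$, then~$k=1$, and~(B1) gives $S_pY(z)\ge1$.
If~$n\ge n_0$, then~(B2) gives
$$ S_pY(z)\ge1+\tfrac\eta2W_n+\tfrac k2. $$

Fix~$y$, a root, and the~$p-1$ symbols that follow it.
The corresponding points~$z$ in~\eqref{e:sum} lie in two arcs on which~$f^p$ is monotone, with an image of length~$O(L)$.
So there are~$O(L)$ of them.
The~$p-1$ symbols consist of a word of length~$n$ and of~$k-1$ further symbols.
Thus~\eqref{e:sum} is at most $O(L)e^{-t}$ times the sum of a constant depending on~$m$ and~$n_0$, and of
$$ \sum_{k\ge1}m^ke^{-tk/2}\cdot\sum_{\text{roots}}\ \sum_{n\ge n_0}\ \sum_{|w|=n}\sup e^{-t\eta W_n/2}, $$
with the supremum as in~(B3).
By~(B1) and~(B3), this bound tends to~$0$ as~$t\to+\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pressure}]
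By ergodic decomposition it is enough to consider an ergodic measure~$\mu$.
No critical point returns to the critical set, so almost every orbit avoids it.
Cut such an orbit into consecutive blocks, the block starting at~$z$ having length~$p(z)$.

\partn{1}
The function~$Y$ is bounded from above, and~$S_nY\ge0$ whenever~$n$ is the end of a block.
So $\int Y\,d\mu\ge0$.
This gives the bound on the Lyapunov exponents, and shows that~$\log d$ is integrable.
Since $p(z)\le C(1+|\log d(z)|)$, the function~$p$ is integrable.
Choose~$p_0$ with $\int_{\{p>p_0\}}p\,d\mu<1/2$.
By Birkhoff's theorem, at least half of the time is spent in blocks of length at most~$p_0$.
Each of them contributes at least~$1$ to~$S_nY$, so $\chi(\mu)>\chi_*$.

\partn{2}
Let~$1/J(z)$ be the conditional mass of~$z$ in the finite set $F^{-1}(F(z))$.
The exponents are positive, so $h_\mu\le\int\log J\,d\mu$ by~\cite{LW18}.
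Let~$\cE^n$ be the set of points for which~$n$ is the end of a block, and let~$t$ be as in Lemma~\ref{l:excess}.
By induction on the last block, \eqref{e:sum} implies $\sum_{z\in\cE^n\cap F^{-n}(y)}e^{-tS_nY(z)}\le1$ for all~$y$.
The conditional mass of~$z$ in $F^{-n}(F^n(z))$ is $\exp(-S_n\log J(z))$, so
$$ \int_{\cE^n}\exp(S_n\log J-tS_nY)\,d\mu\le1. $$
By the Borel--Cantelli lemma, almost every point satisfies $S_n\log J\le tS_nY+2\log n$ at all sufficiently late ends of blocks.
Hence $h_\mu\le t\int Y\,d\mu$, that is, $P_F(t)\le-t\chi_*$.

\partn{3}
By part~2 of Proposition~\ref{p:annealed}, $\lambda$-almost every point satisfies $\Pi_k\ge C^{-k}$ for large~$k$.
By~\eqref{e:gap} it has infinitely many large times.
The corresponding cells shrink to the point, and each is mapped onto~$\Omega$ by an iterate.
So~$F$ is topologically exact.

\partn{4}
Suppose~\eqref{e:attained} holds.
By~(B2) there are critical values~$v$ and large times~$n\to+\infty$ such that $W_n/n\to0$.
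Let~$i$ be the symbol of the root, let~$w$ consist of the first~$n$ symbols of~$v$, and consider the fiber over the periodic sequence~$(iw)^\infty$.
On one side of its critical point take the arc on which $1\le D_n\Delta\le4$.
By Lemma~\ref{l:distortion}, $f^{n+1}$ maps this short arc onto an interval of length larger than~$2$, so the arc contains a fixed point of~$F^{n+1}$.
At this point $|Df^{n+1}|\le C(LD_n)^{1/2}$, and therefore $S_{n+1}Y\le\frac12W_n+C$.
These periodic orbits show that $\chiinf(F)\le\chi_*$.
\end{proof}

\section{Parameters}\label{s:parameters}
This section is devoted to the proof of Proposition~\ref{p:parameters}.
Fix a family in~$\cU$.
All orbits are critical orbits, and $s$, $\kappa$ and~$\nu$ are functions of~$a$.
The constants~$C$ do not depend on~$n_0$.

\subsection{The first iterates}
Let~$\varepsilon_1>0$ be a constant to be chosen at the end, in terms of~$\varepsilon$ and~$m$.

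\begin{lemm}\label{l:start}
If~$m$ is large in terms of~$\varepsilon$, then there are $n_0\ge8/\gamma$ and~$\delta_1>0$ such that the following set~$E_{n_0}$ has measure at least~$1-\varepsilon/2$: The set of parameters for which every critical value satisfies
$$ d_{j-1}\ge\delta_1\ \text{ and }\ W_j\ge0\quad(1\le j\le n_0),\qquad m^{n_0}e^{-sW_{n_0}}\le\varepsilon_1. $$
\end{lemm}
\begin{proof}
Let~$(y_j)$ be independent and uniform on~$\T$, and put $V_n:=\sum_{j<n}(\log|\psi'(y_j)|+\kappa_\infty)$.
The infimum of $V_n/n-\kappa_\infty$ is almost surely finite, and its law does not depend on~$m$.
Since $\kappa_\infty\ge\log m$, for large~$m$ we have $V_n\ge B+1$ for all~$n\ge1$ with probability at least~$1-\varepsilon/10$.
The expectation of~$me^{-s_\infty V_1}$ is~$1$, so by Jensen's inequality and the law of large numbers $m^ne^{-s_\infty V_n}\to0$ almost surely.
We can thus choose~$n_0$ and~$\delta_1$ so that the limit versions of all of the conditions hold, with room to spare, with probability at least~$1-\varepsilon/5$.

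For each of the two critical orbits of the model, the law of $(x_0,\ldots,x_{n_0-1})$ tends to that of $(y_0,\ldots,y_{n_0-1})$ as~$L\to+\infty$.
Indeed, $x_0=a\pm L/8$ is uniform.
If $d_0,\ldots,d_{j-1}$ are bounded from below, then~$j$ is large, and on a cell of time~$j$ the point~$x_j$ is asymptotically uniform while the earlier ones are asymptotically constant.
For small~$\tau$ every critical orbit of~$F_a$ stays close to one of these two up to time~$n_0$.
\end{proof}

For~$n>n_0$ let~$E_n$ be the set of~$a$ in~$E_{n_0}$ such that~$W_j\ge0$ for $1\le j\le n$ and every critical value.
Put
$$ \vartheta:=\frac1{2n_0},\qquad\epsilon:=\frac{\min\{\gamma^2,\vartheta\}}{1000},\qquad r_n:=L^{-(1-\vartheta)n}. $$
Let~$E_n^+$ be the open $r_n$-neighborhood of~$E_n$, and put $E^+_{n_0-1}:=E^+_{n_0}$.
These sets decrease, and~$E_n^+$ has at most~$1/r_n$ boundary points.
An error is \emph{negligible} if it is at most~$C^nL^{-\epsilon n}$.
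The sum of negligible errors over~$n\ge n_0$ is~$o(1)$.

We record two facts.
First, by part~1 of Proposition~\ref{p:annealed},
\begin{equation}\label{e:freeze}
\text{$s$, $\kappa$ and~$\nu$ vary by at most~$L^{-250\epsilon n}$ on an interval of length~$Cr_n$.}
\end{equation}
Second, if~$a$ is in~$E_{n-1}^+$ and $\Pi_n\ge L^{-\epsilon n}$, then $D_j\ge L^{j/2}$ for all~$j\le n$, so~\eqref{e:trans} holds.
For~$j\ge n/2$ this follows from $\Pi_j\ge\Pi_n$.
For~$j\le n/2$ it follows from~\eqref{e:lip}, because~$a$ is within~$L^{-3n/4}$ of a parameter at which $\Pi_j\ge C^{-j}$.

\subsection{A supermartingale}
Put $\varrho_n:=L^{-12\epsilon n}$.
For~$z'$ in~$\Omega$, let $k_n(\cdot,z')$ be the function $\zeta(\dist(\cdot,z')/\varrho_n)$, normalized to have $\lambda$-integral~$1$.
Put $H_{a,n}:=\int k_n(\cdot,z')\,d\nu_a(z')$.
A ball of radius~$\varrho_n$ centered in~$\Omega$ has $\lambda$-measure at least~$c\varrho_n^2$.
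Hence $H_{a,n}\le C\varrho_n^{-2}$, the kernel has Lipschitz constant at most~$C\varrho_n^{-5}$ in each variable, and
\begin{equation}\label{e:mollify}
\lambda(H_{a,n})=\nu_a(1),\qquad|\lambda(\rho H_{a,n})-\nu_a(\rho)|\le C\varrho_n\|\rho\|.
\end{equation}

We replace the barrier at~$W=0$ by the soft barrier $\Upsilon(W):=\min\{1,e^{40W}\}$.
Put
$$ \Phi_n:=1_{E_n^+}(a)\prod_{j=1}^n\Upsilon(W_j),\qquad\zeta_n:=1-\zeta(L^{\epsilon n}d). $$
Denote by~$\int_n$ the sum over the roots of~$m^n$ times the integral over~$(a,\theta)$ in~$\T\times\Sigma$.
So a cell $I\times[w]$ of time~$n$ has mass~$|I|$.
Put
\begin{align*}
M_n&:=\int_n\Phi_n\,e^{-sW_n}H_{a,n}(v_n),\\
N_{n+1}&:=\int_{n+1}(\Phi_n-\Phi_{n+1})\,\zeta_n(v_n)\,e^{-sW_{n+1}}H_{a,n+1}(v_{n+1})\ge0.
\end{align*}
The second quantity is the mass absorbed at time~$n+1$.

\begin{lemm}\label{l:martingale}
For~$n\ge n_0$ we have $M_{n+1}+N_{n+1}\le M_n$, up to a negligible error.
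\end{lemm}
\begin{proof}
Note that $\Phi_ne^{-sW_n}\le\min\{1,e^{39W_n}\}$ and $e^{W_n}\le C^n\Pi_n$.
Moreover $H_{a,n+1}\le CL^{27\epsilon n}$.
So the part of~$M_{n+1}$ where $\zeta_n(v_n)<1$ is negligible, and it is enough to compare~$M_n$ with
$$ M_n':=\int_{n+1}\Phi_n\,e^{-sW_n}\cdot\bigl(\zeta_n\,e^{-sX}H_{a,n+1}\circ F_a\bigr)(v_n). $$
Both integrands are at most $CL^{28\epsilon n}\min\{1,e^{39W_n}\}$.
So inserting the factor $1-\zeta(L^{\epsilon n}\Pi_n)$ in both integrals produces a negligible error.

Take a partition of unity of the parameter circle by hat functions, whose supports have length comparable to $r':=L^{-\vartheta n/2}r_n$.
The hats whose support meets~$\partial E_n^+$ have total integral at most~$CL^{-\vartheta n/2}$, so their contribution is negligible.
Let~$h$ be a hat supported in~$E_n^+$, and fix~$b$ in~$E_n$ within~$r_n$ of its support.
In both integrals replace $s$, $\kappa$ and~$H$ by their values at~$b$.
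In~$M_n'$ also replace the last factor by its version for~$F_b$.
We do not change the orbit $v_0,\ldots,v_n$.
By~\eqref{e:freeze} and the bounds on the kernel, the error summed over all hats is negligible.

Let~$\Psi\le1$ be the resulting weight, the product of~$h$, $1-\zeta(L^{\epsilon n}\Pi_n)$, $\prod_j\Upsilon(W_j)$ and~$e^{-sW_n}$.
Then $\int_n\Psi\,\varphi(v_n)=\lambda(\rho\varphi)$ for every~$\varphi$, where
$$ \rho(\theta,y):=\sum_{\text{roots}}\ \sum_{|w|=n}\ \sum_{a\,:\,x_n(a,w\theta)=y}\frac{\Psi}{|\partial_ax_n|}. $$
Where~$\Psi\ne0$ we have $D_n\ge L^{n-\epsilon n}$ and $\ell_n\ge L^{-2\epsilon n}$, and~\eqref{e:trans} holds.
By Lemma~\ref{l:distortion}, the solutions~$a$ are at least $cL^{-n-2\epsilon n}$ apart.
So the inner sum has at most $Cr'L^{n+2\epsilon n}$ terms, each at most~$2L^{-n+\epsilon n}$.
When~$(\theta,y)$ moves at unit speed we have $D_n|\dot a|\le C$.
By the same lemma, and because~$\log\Upsilon$ is Lipschitz and~$r'D_n\ge1$, the derivative of a term is at most~$CL^{2\epsilon n}$ times the bound on the term.
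Therefore $\|\rho\|\le C^nL^{5\epsilon n}r'$.

In the rest of the proof the map is~$F_b$.
Put
$$ \rho'(y):=\sum_{z\in F^{-1}(y)}\frac{\zeta_n\,e^{-sX}\rho}{|f'|}(z). $$
The sum has at most~$CL$ terms, and $d\ge L^{-\epsilon n}$ at each non-zero term.
So $\|\rho'\|\le CL^{4\epsilon n}\|\rho\|$.
The contributions of the hat to~$M_n$ and~$M_n'$ are $\lambda(\rho H_{b,n})$ and $\lambda(\rho'H_{b,n+1})$.
By~\eqref{e:mollify} they equal~$\nu_b(\rho)$ and~$\nu_b(\rho')$, up to~$r'$ times a negligible error.
Now~$F_b$ is $n$-tame and $Z_{n-1}(s,\rho')=Z_n(s,\zeta_n\rho)$.
By part~2 of Proposition~\ref{p:annealed}, up to the same kind of error we have $\nu_b(\rho')=\nu_b(\zeta_n\rho)\le\nu_b(\rho)$.
Summing over the at most~$C/r'$ hats completes the proof.
\end{proof}

\subsection{Counting the low orbits}
The previous lemma holds at the critical exponent~$s$.
At the larger exponent~$s_1$ the mass grows by a definite factor at each step.
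As it stays bounded, a definite part of it must be absorbed.
This yields the convergence of the postcritical series.

Fix~$C_1\ge3$ such that $X\ge3-C_1$ on~$\{d\ge\delta\}$.
Let~$\cC_n$ be the collection of maximal cells of time~$n$, for all roots, around points with~$a$ in~$E_{n-1}^+$ and $W_n\ge-C_1$.
Let~$\cC_n^+$ consist of those that contain a point with~$W_n\ge-1$, and put
$$ A_n:=\sum_{S\in\cC_n^+}\int_n1_S\,\Phi_n\,e^{-s_1W_n}. $$
On a cell $I\times[w]$ in~$\cC_n$ we have $\Pi_n\ge C^{-n}$.
Since $\vartheta n\ge1/2$, it follows that
$$ |I|\le C^nL^{1/4-n}\le C^nL^{-\vartheta n/2}r_n. $$
So the cells for which~$I$ meets $\partial E_{n-1}^+\cup\partial E_n^+$ make a negligible contribution to the integrals below, and we ignore them.
On each of the others, Lemma~\ref{l:cell} and~\eqref{e:freeze} show that $\Phi_{n-1}$, $\Phi_n$, $e^{-sW_n}$ and~$e^{-s_1W_n}$ are constant up to a factor~$1+o(1)$.
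By~\eqref{e:mollify}, they also show that the average of~$H_{a,n}(v_n)$ over the cell is~$1+o(1)$.

\begin{lemm}\label{l:green}
We have $\sum_{n\ge n_0}A_n\le C\varepsilon_1+o(1)$.
\end{lemm}
\begin{proof}
We have $r_{n_0}=L^{1/2-n_0}$, so on~$E_{n_0}^+$ the points $v_0,\ldots,v_{n_0-1}$ are within~$CL^{-1/2}$ of their positions for a parameter in~$E_{n_0}$.
Hence~$n_0$ is large and $m^{n_0}e^{-sW_{n_0}}\le2\varepsilon_1$ on~$E_{n_0}^+$.
Averaging over cells gives $M_{n_0}\le C\varepsilon_1+o(1)$.
By Lemma~\ref{l:martingale},
\begin{equation}\label{e:absorbed}
\sup_nM_n+\sum_nN_n\le C\varepsilon_1+o(1).
\end{equation}
On a cell in~$\cC_n$ we have $e^{-s_1W_n}\le Ce^{-sW_n}$.
So $A_n\le CM_n$ up to a negligible error, and the sequence~$(A_n)$ is bounded.

Let~$S$ be a cell in~$\cC_n^+$ lying over~$E_n^+$, and let~$S^\circ$ be the part of~$S$ where $d(v_n)\ge\delta$.
By Lemma~\ref{l:cell} and~\eqref{e:strict},
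$$ \int_{n+1}1_{S^\circ}\Phi_n\,e^{-s_1W_{n+1}}\ge\Theta\int_n1_S\Phi_n\,e^{-s_1W_n}. $$
On~$S^\circ$ we have $\ell_{n+1}\ge L\delta^2/4\ge R$ and $W_{n+1}\ge-C_1$.
So~$S^\circ$ is covered by cells~$S'$ in~$\cC_{n+1}$, and $\zeta_n(v_n)=1$ on them.

On such a cell write $\Phi_{n+1}=q\Phi_n$, where $q=\Upsilon(W_{n+1})1_{E_{n+1}^+}$ has oscillation~$o(1)$.
The contribution of~$S'$ to~$N_{n+1}$ is at least
$$ c\,\inf_{S'}(1-q)\int_{n+1}1_{S'}\Phi_n\,e^{-s_1W_{n+1}}. $$
If~$S'$ is not in~$\cC_{n+1}^+$, then $q\le1/2$.
If it is, then its contribution to~$A_{n+1}$ is at least~$\inf_{S'} q$ times the same integral.
In both cases $(1-o(1))$ times this integral is at most the contribution of~$S'$ to $A_{n+1}+CN_{n+1}$.
Summing, and putting $\Theta_1:=(1+\Theta)/2>1$, we obtain up to a negligible error
$$ \Theta_1A_n\le A_{n+1}+CN_{n+1}. $$
Since~$(A_n)$ is bounded, we can iterate this inequality indefinitely.
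The lemma then follows from~\eqref{e:absorbed}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:parameters}]
For~$n\ge n_0$ let~$\cF_n$ be the set of~$a$ in~$E_n$ for which there are a critical value and~$k\ge1$ such that~$n$ is large, none of $n+1,\ldots,n+k-1$ is, and
\begin{equation}\label{e:fail}
\Pi_k(v_n)<e^{-(1-\eta)W_n}.
\end{equation}
We claim that $|\cF_n|\le CA_n$.

A pair~$(a,\theta)$ as above lies in a cell $S=I\times[w]$ in~$\cC_n^+$.
Here $I\subset E_n^+$ and $\Phi_n\ge1/2$ on~$S$.
Fix~$b$ in~$I\cap E_n$, and a value~$W\ge0$ taken by~$W_n$ on~$S$.
Take the least~$k$ in~\eqref{e:fail}.
By~\eqref{e:gap} we have $e^{-W_n}\le\Pi_{k-1}(v_n)\le L^{-(k-1)/5}$.
So $k\le1+Cn/\log L$, and
$$ \Pi_k(v_n)\le\varrho:=\min\{2e^{-(1-\eta)W},L^{-(k-1)/5}\}. $$
Note that $L^{k-1}|I|\le\varrho$.
Let~$j\ge0$ be the least integer with $L^{-2j}\le\varrho$, so $m^j\le m\varrho^{-\eta}$.
Let~$\theta'$ share its first $n+k+j$ symbols with~$\theta$.
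By~\eqref{e:lip} and Lemma~\ref{l:distortion}, the function~$\Pi_k$ of the map~$F_b$ is at most~$C\varrho$ at~$v_n(a,\theta')$.
By Lemma~\ref{l:cell} and part~2 of Proposition~\ref{p:annealed}, the parameters in~$I$ that fail with these~$w$ and~$k$ thus have measure at most
$$ 2m^{k+j}|I|\cdot C^k\varrho^{s_2}\le C^k|I|\varrho^{s_2-\eta}\le C^kL^{-\eta(k-1)/5}\,|I|\,e^{-s_1W}. $$
The last inequality uses the choice of~$\eta$.
Summing over~$k$ and~$S$ proves the claim.

Let~$a$ be in~$E_{n_0}$ and in no~$\cF_n$.
We show by induction on~$p>n_0$ that~$a$ is in~$E_p$ and that~(B2) holds.
Given a critical value, let~$n\ge n_0$ be its last large time smaller than~$p$.
Then~$a$ is in~$E_n\setminus\cF_n$.
Since $\kappa+2u\ge2$, the negation of~\eqref{e:fail} gives $W_p\ge\eta W_n+2(p-n)\ge0$.
So~$a$ satisfies~(B1) and~(B2).

For~$a$ in~$E_n$, a non-zero term of order~$n$ in~(B3) comes from a cell in~$\cC_n^+$ on which~$\Phi_n\ge1/2$.
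So the integral over~$\bigcap_nE_n$ of the sum in~(B3) is at most $C\sum_nA_n$, and~(B3) holds almost everywhere on this set.
By Lemmas~\ref{l:start} and~\ref{l:green}, the barrier condition fails on a set of measure at most $\varepsilon/2+C\varepsilon_1+o(1)$.
The constant~$C$ depends only on~$m$, so we can take $\varepsilon_1=\varepsilon/(4C)$.
\end{proof}

\section{The critical line is attained}\label{s:line}
In this section we prove Proposition~\ref{p:line}.
We first find a horseshoe on which the averages of~$X$ are small and which is thick in the direction of the fibers.
We then show that after a perturbation some critical orbit falls on it.

\subsection{A thick horseshoe}
Put $U:=[-\frac18,\frac18]$ and $U':=[-\frac16,\frac16]$, and note that~$d\ge1/2$ over~$U$.
A \emph{branch}~$\varphi$ of length~$N$ consists of a word~$w$ of length~$N$ and of inverse branches $\varphi_\theta:U'\to\operatorname{int}U$ of the fiber maps of~$F^N$ over~$w\theta$, depending continuously on~$\theta$ in~$[0,1]$.
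Its \emph{size} is $|\varphi|:=\inf|\varphi_\theta'|$.
Branches can be composed, and the size is super-multiplicative.
Distinct branches with the same word have disjoint images for each~$\theta$.

\begin{lemm}\label{l:horseshoe}
Let~$F$ be tame and~$\eta'>0$.
Then there is a finite set~$\cW$ of branches of a common length~$N$, which can be taken arbitrarily large, such that:
\begin{enumerate}
\item[1.]
$\sum_{\varphi\in\cW}|\varphi|>1$.
\item[2.]
On the image of each branch $\ell_N>2R$ and $S_NX<\eta'N$.
\item[3.]
For some~$q$, each word starts with~$1^q2$, ends with~$2$, and contains~$1^q$ only once.
\end{enumerate}
\end{lemm}
\begin{proof}
Let~$\eta_1>0$ be small and~$N_1$ large.
Consider the measure $m^{N_1}e^{-sS_{N_1}X}\lambda$, whose mass is~$1+o(1)$ by Proposition~\ref{p:annealed}.
Consider the points whose last large time up to~$N_1$ is~$N_1-k$, with~$k\ge1$.
By~\eqref{e:gap} and Lemma~\ref{l:cell} at time~$N_1-k$, their mass is at most
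$$ 2Z_{N_1-k}(s,1)\,C^k\int_{\{\Pi_k\le L^{-k/5}\}}\Pi_k^{-s}d\lambda\le C^kL^{-(s_2-s)k/5}. $$
The sum over~$k$ is~$o(1)$.
For~$h>0$, the set where $|S_{N_1}X|>\eta_1N_1$ has mass at most
$$ e^{-h\eta_1N_1}\bigl(Z_{N_1}(s-h,1)+Z_{N_1}(s+h,1)\bigr). $$
For small~$h$ this tends to~$0$ as~$N_1\to+\infty$, by part~3 of Proposition~\ref{p:annealed}.
So the points at which~$N_1$ is large and $|S_{N_1}X|\le\eta_1N_1$ have mass at least~$1/2$.
The cells $I\times[w]$ around them therefore satisfy $\sum|I|\ge\frac14e^{-\eta_1N_1}$.
Each such cell contains the images of inverse branches defined on~$U'$ of total size at least~$|I|/2$.

For a given symbol, the inverse branches of~$f$ from a short arc into~$U$ have total size at least~$1/5$.
Put one such step before the inverse branches just found.
Put $N_2:=\lceil\eta_1N_1\rceil$ branches of length~$1$ after them, the last with symbol~$2$ and the others with arbitrary symbols.
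We obtain branches of length $q:=N_1+N_2+1$ and of total size at least
$$ c\,e^{-\eta_1N_1}(m/5)^{N_2-1}\ge2, $$
on which $S_qX\le C\eta_1q$.
Let~$\cW$ consist of the compositions of~$q+1$ branches of length~$1$ spelling~$1^q2$, followed by~$k$ of these branches.
The total size is at least $5^{-q-1}2^k$.
For small~$\eta_1$ and large~$k$ we obtain parts~1 and~3 and the bound on~$S_NX$.
Finally, the definition of~$\ell$ gives
\begin{equation}\label{e:compose}
\ell_{n+n'}(z)^{-1}\le\ell_{n'}(z_n)^{-1}\bigl(1+\ell_n(z)^{-1}\bigr).
\end{equation}
Every piece has $\ell\ge R/2$, and the last one has $\ell\ge L/8$.
So $\ell_N\ge L/16>2R$.
\end{proof}

\subsection{Perturbations}
For an integer~$j\ge1$, let~$\cX_j$ be the set of admissible maps such that $W_n\ge\max\{0,n/j-j\}$ for all~$n\ge1$ and every critical value.
It is closed, because~$\kappa$ is continuous.
A map satisfying~(B1) and belonging to no~$\cX_j$ satisfies~\eqref{e:attained}.

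\begin{lemm}\label{l:perturb}
Let~$(F_a)$ be a family in~$\cU$ with~$F_{a_0}$ in~$\cX_j$.
There are an open interval~$A$ containing~$a_0$, finitely many smooth functions~$\beta_w$ on~$\T^2$, and a cube~$\bB$ centered at~$0$, such that the maps $F_{a,b}:=F_a+(0,\sum_wb_w\beta_w)$ have the following property.
For almost every~$(a,b)$ in~$A\times\bB$ with~$F_a$ in~$\cX_j$, the map~$F_{a,b}$ is not in~$\cX_j$.
\end{lemm}
\begin{proof}
Apply Lemma~\ref{l:horseshoe} to~$F_{a_0}$ with $\eta'=1/(2j)$ and~$N$ large in terms of~$L$.
For each word~$w$ of a branch in~$\cW$, let~$\beta_w$ be~$1$ near the circles of~$K(F_{a_0})$ over~$[w]$, and~$0$ near the other circles.
If~$A$ and~$\bB$ are small, then the families $a\mapsto F_{a,b}$ are in~$\cU$ and are described by the second part of Lemma~\ref{l:reduction}.
Moreover, the branches persist with the same properties, even when~$|\varphi|$ is replaced by its infimum over~$A\times\bB$.
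We use this size from now on.
Put $\varsigma:=\sum_\cW|\varphi|>1$, and give the sequences $\up$ in~$\cW^{\mathbb{N}_0}$ the Bernoulli law with weights~$|\varphi|/\varsigma$.
Such a sequence determines a base point~$\theta(\up)$, by concatenation of words, and a point $y_{\up}(a,b)$ in~$U$ whose orbit follows the branches.
By part~3 of Lemma~\ref{l:horseshoe}, along~$2^n\theta(\up)$ the translation~$b_w$ is applied exactly at the start of the branches with word~$w$.
Constants~$C'$ and~$c'$ may depend on~$L$, $\cW$ and~$\bB$.

\partn{1}
We estimate the dependence on~$b_w$ of the orbit~$(x_i)$ of~$y_{\up}$.
We have
$$ \partial_{b_w}x_i=-\sum_{l\ge i}\frac{\partial_{b_w}f_l}{Df^{l+1-i}(z_i)}, $$
where~$f_l$ is the map at time~$l$.
Let~$l^+\ge l$ be the first start of a branch.
By Lemma~\ref{l:reduction}, $|\partial_{b_w}f_l|\le2L^{-2(l^+-l)}$.
By~\eqref{e:compose} the time~$l^+$ is large, so the denominator is at least $2^{l^+-i}L^{-(l^+-l)}$ in absolute value.
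Hence $|\partial_{b_w}x_i|\le C$, and
\begin{equation}\label{e:main term}
\partial_{b_w}y_{\up}=-\frac{1_{\{\text{the word of $\varphi_0$ is $w$}\}}}{f_0'(y_{\up})}+O(\tau+2^{-N}).
\end{equation}
Similarly, $|\partial_ax_i|\le C'$.

\partn{2}
Fix~$a$ in~$A$ with~$F_a$ in~$\cX_j$, and a root with symbol~$2$.
By~\eqref{e:gap}, the critical value~$v(a,2^\infty)$ of~$F_a$ has arbitrarily late large times~$n$.
Fix one, let~$D_n$ be the corresponding derivative, and put $I_n:=[a-4/D_n,a+4/D_n]$.
Consider the critical orbit of~$F_{a',b}$ over~$2^n\theta(\up)$, for~$a'$ in~$I_n$.
By Lemmas~\ref{l:reduction} and~\ref{l:distortion}, its position at time~$n$ is monotone in~$a'$, with derivative comparable to~$D_n$, and depends on~$(b,\up)$ by~$O(\tau)$.
So it covers a lift of~$U'$ that can be chosen independently of~$(b,\up)$.
If~$n$ is large enough, there is thus a unique $a_{\up}(b)$ in~$I_n$ at which it equals~$y_{\up}$ in this lift.

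Denote by a dot the derivative in~$b_w$ along the curve $(a_{\up}(b),b)$.
By part~1 we have $|\dot a_{\up}|\le C/D_n$.
The whole critical orbit then satisfies $|\dot x_i|\le C$, by Lemma~\ref{l:distortion} for~$i<n$ and by part~1 for~$i\ge n$.
Along this orbit $W_{n+kN}\le W_n+kN/(2j)$ for every~$k$.
So for $a'=a_{\up}(b)$ the map~$F_{a',b}$ is not in~$\cX_j$.

\partn{3}
Suppose that~$\up$ and~$\up'$ first differ at the index~$l$.
Put $J:=n+lN$ and $\cD:=D_n/\prod_{i<l}|\varphi_i|$.
We claim that for all~$\varrho>0$,
\begin{equation}\label{e:transversality}
\bigl|\{b\in\bB\mid|a_{\up}(b)-a_{\up'}(b)|\le\varrho\}\bigr|\le C'\cD\varrho.
\end{equation}
We can assume $\cD\varrho\le c'$.
Along both critical orbits~\eqref{e:trans} holds, the times~$J$ and~$J+N$ are large, and $D_J\le2\cD$.

Suppose first that~$\varphi_l$ and~$\varphi_l'$ have the same word.
If $|a_{\up}-a_{\up'}|\le\varrho$, then Lemma~\ref{l:distortion} at time~$J+N$ shows that the two orbits are within $C\cD\varrho+\tau L^{-2N}$ of each other at time~$J$.
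But at that time they lie in~$\varphi_l(U)$ and~$\varphi_l'(U)$.
These sets are at least~$cL^{-N}$ apart, because the images of~$U'$ are disjoint.
So the set in~\eqref{e:transversality} is empty.

Suppose now that the word~$w$ of~$\varphi_l$ differs from that of~$\varphi_l'$.
At the parameter $(a_{\up}(b),b)$, let~$(x_i)$ and~$(x_i+\Xi_i)$ be the critical orbits over~$2^n\theta(\up)$ and~$2^n\theta(\up')$.
For~$i<J$ their maps at time~$i$ are $\tau L^{-2(J-i)}$-close in~$C^1$, by Lemma~\ref{l:reduction}.
Using $|\dot x_i|\le C$ we obtain
$$ |\Xi_{i+1}|\le L|\Xi_i|+\tau L^{-2(J-i)},\qquad|\dot\Xi_{i+1}|\le L|\dot\Xi_i|+CL|\Xi_i|+C\tau L^{-2(J-i)}. $$
The initial values are $O(\tau L^{-2J})$, so $|\Xi_J|+|\dot\Xi_J|\le C\tau$.
Let~$y$ and~$y'$ be the points determined by the tails of~$\up$ and~$\up'$ from the index~$l$, at this same parameter.
Put $T(b):=y+\Xi_J-y'$, so~$|T|<1/2$.
By~\eqref{e:main term} and $|\dot a_{\up}|\le C/D_n$, we have $|\dot T|\ge1/(2L)$ on~$\bB$.
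On the other hand, $T$ is, modulo~$1$, the displacement at time~$J$ between the second critical orbit and~$y'$.
This displacement vanishes at the parameter~$a_{\up'}(b)$.
So by Lemma~\ref{l:distortion}, $|a_{\up}-a_{\up'}|\le\varrho$ implies $|T|\le C'\cD\varrho$.
Integrating first in~$b_w$ gives~\eqref{e:transversality}.

\partn{4}
Let~$\mu_b$ be the law of~$a_{\up}(b)$.
Since $\sum_\cW(|\varphi|/\varsigma)^2/|\varphi|=1/\varsigma$, inequality~\eqref{e:transversality} gives
$$ \int_\bB\frac1\varrho(\mu_b\times\mu_b)\{|a'-a''|\le\varrho\}\,db\le C'D_n\sum_{l\ge0}\varsigma^{-l}\le\frac{C'}{|I_n|}. $$
By the Cauchy--Schwarz inequality, the integrand is at least the inverse of the measure of the $\varrho$-neighborhood of the support of~$\mu_b$.
Every point of this support is of the form~$a_{\up}(b)$.
Letting~$\varrho\to0$ and using part~2,
$$ \int_\bB\frac{|I_n|}{|\{a'\in I_n\mid F_{a',b}\notin\cX_j\}|}\,db\le C'. $$
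This holds for arbitrarily large~$n$.
By Fatou's lemma, for almost every~$b$ the parameter~$a$ is not a density point of $\{a'\mid F_{a',b}\in\cX_j\}$.
The lemma now follows from the theorems of Fubini and of Lebesgue.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:line}]
Given~$j$ and~$k$, consider the~$C^r$ families in~$\cU$ for which $K:=\{a\mid F_a\in\cX_j\}$ has measure less than~$1/k$.
By Baire's theorem it is enough to show that they form an open and dense set.
Since~$\cX_j$ is closed, the set~$K$ is compact and depends upper semi-continuously on the family.
This gives openness.

To prove density, fix a family.
Choose finitely many disjoint closed intervals, each contained in an interval~$A$ given by Lemma~\ref{l:perturb}, that cover~$K$ except for a set of measure less than~$1/(2k)$.
Over each of them perform the corresponding perturbation, multiplied by a cut-off function of~$a$ equal to~$1$ on that interval, the supports being disjoint.
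By Lemma~\ref{l:perturb} and Fubini's theorem, the vectors~$b$ can be chosen arbitrarily small and so that almost no parameter of~$K$ in these intervals remains in~$\cX_j$.
If they are small enough, then by upper semi-continuity the parameters outside~$K$ that enter~$\cX_j$ have measure less than~$1/(2k)$.
This completes the proof.
\end{proof}

\end{document}
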